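\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\n}{{\bf n}}
\newcommand{\m}{{\bf m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ent}{\mathsf{h}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\done}{\hfill$\Box$\medskip}

\title{The extent of isomorphism rigidity\\ for algebraic $\Z^d$-actions}
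\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schmidt conjectured that measurable conjugacies between mixing zero entropy
algebraic $\Z^d$-actions are affine, and Bhattacharya showed that this is false.
We prove that, for every such action, the conjecture holds on each layer of the
filtration by entropy rank. On finite dimensional groups we determine how far it
fails. Every measurable conjugacy is a polynomial of degree at most $d-1$, and
this bound is attained. For expansive actions an algebraic criterion decides
whether non-affine self-conjugacies exist. On pro-$p$ groups, measurable
conjugacy implies algebraic conjugacy if and only if $p\ge d$.
\end{abstract}

\section{Introduction}

Let $d\ge2$. An {\it algebraic $\Z^d$-action} $(X,\alpha)$ consists of a compact
metrizable abelian group $X$ and a homomorphism $\alpha$ from $\Z^d$ to the
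group of continuous automorphisms of $X$. We equip $X$ with its Haar measure
$\lambda_X$. Commuting toral automorphisms and group shifts are the standard
examples, but $X$ may also be infinite dimensional.

Let $(Y,\beta)$ be a second such action. A Borel map $f:X\to Y$ is
{\it equivariant} if $f\circ\alpha(\n)=\beta(\n)\circ f$ a.e.\ for all
$\n\in\Z^d$. It is then called a {\it measurable conjugacy} if it is an
isomorphism of measure spaces, and an {\it algebraic conjugacy} if it is an
isomorphism of compact groups. We write $\Delta_hf(x)=f(x+h)-f(x)$, and say that
$f$ is a {\it polynomial of degree at most $m$} if
$\Delta_{h_0}\cdots\Delta_{h_m}f=0$ a.e.\ for all $h_0,\dots,h_m\in X$. The
polynomials of degree at most one are the {\it affine} maps, that is, the sums
of a constant and a continuous homomorphism.

The rigidity theorems of \cite{KKS} and \cite{KS} led K.~Schmidt to the
following conjecture (cf.\ \cite{Sc2}, Conjecture 3.5).

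\medskip\noindent{\bf Conjecture.} {\it Every measurable conjugacy between
mixing zero entropy algebraic $\Z^d$-actions is affine. In particular, two such
actions which are measurably conjugate are algebraically conjugate.}

\medskip
Bhattacharya \cite{B1} disproved this for $d\ge8$ by means of a quadratic map on
a zero dimensional group, and Bhattacharya and Schmidt \cite{BS} gave examples
with $d=3$. On zero dimensional groups measurable conjugacies are nevertheless
continuous \cite{B2}. The conjecture has been confirmed for various classes of
actions in \cite{BS}, \cite{E}, \cite{EL} and \cite{EW}. The result closest to
ours is that of Bhattacharya \cite{B3}. He proved the conjecture when all
subactions of rank less than $d$ have completely positive entropy, which covers
$d=2$, and deduced it for conjugacies between prime actions.

In this note we first prove a rigidity theorem under no hypotheses other than
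those of the conjecture. The dual groups $M=\widehat X$ and $N=\widehat Y$ are
modules over $R=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, where
$u^\n b=b\circ\alpha(\n)$. By the {\it dimension} of an ideal $I\subset R$ we
mean the Krull dimension of $R/I$, and the dimension of $b\in M$ is that of its
annihilator $\ann(b)$. This is the algebraic form of the entropy rank (cf.\
\cite{ELMW}). Let $M_k\subset M$ be the submodule of elements of dimension at
most $k$, and let $X_k=M_k^\perp$. If $\alpha$ is mixing and has zero entropy,
then
$$X=X_0\supset X_1\supset\cdots\supset X_{d-1}=\{0\}.$$
We define $N_k$ and $Y_k$ in the same way, and write $\Ass(M)$ for the set of
prime ideals associated with $M$.

\begin{theorem}\label{layers}
Let $(X,\alpha)$ and $(Y,\beta)$ be mixing algebraic $\Z^d$-actions, let $\beta$
have zero entropy, and let $f:X\to Y$ be equivariant.
\begin{enumerate}
\item For $1\le k\le d-1$ there is a continuous equivariant homomorphism
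$\theta_k:X_{k-1}\to Y/Y_k$ such that, for every $h\in X_{k-1}$,
$$f(x+h)=f(x)+\theta_k(h)\pmod{Y_k}\quad\mbox{for a.e. }x.$$
\item If $f$ is a measurable conjugacy, then $\theta_k$ induces an algebraic
conjugacy from $X_{k-1}/X_k$ to $Y_{k-1}/Y_k$, and $\Ass(M)=\Ass(N)$.
\item If $f$ is a measurable conjugacy and all primes in $\Ass(M)$ have the same
dimension, then $f$ is affine.
\end{enumerate}
\end{theorem}

The hypothesis of \cite{B3} forces $X_{d-2}=X$, so the main theorem of that
paper is contained in the case $k=d-1$ of the first assertion.

Our second result describes all equivariant maps under the condition
\begin{equation}\label{star}
\dim\p\le\dim\q\quad\mbox{whenever }\p\in\Ass(N),\ \p\cap\Z=\{0\},\
\q\in\Ass(M).
\end{equation}
For mixing $\alpha$ this holds automatically if $Y$ is finite dimensional, and
in particular if $Y$ is zero dimensional. For a rational prime $p$ and an ideal
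$I\subset R$, let $V_p(I)$ be the zero set of $I$ in the group
$(\overline{\F}_p^{\,\times})^d$. A {\it $p$-component} of $M$ is an irreducible
component of $V_p(\q)$ for some $\q\in\Ass(M)$ containing $p$.

\begin{theorem}\label{poly}
Let $(X,\alpha)$ and $(Y,\beta)$ be mixing algebraic $\Z^d$-actions satisfying
{\rm(\ref{star})}, and let $\beta$ have zero entropy.
\begin{enumerate}
\item Every equivariant map $X\to Y$ agrees a.e.\ with a continuous polynomial
of degree at most $d-1$.
\item Suppose that $N$ is finitely generated, as it is when $\beta$ is
expansive. A non-affine equivariant map $X\to Y$ exists if and only if
$$V_1V_2\cdots V_m\subset V_p(\p)$$
for some prime $p$, some $\p\in\Ass(N)$, some $m\ge2$ and some $p$-components
$V_1,\dots,V_m$ of $M$, not necessarily distinct. If $(X,\alpha)=(Y,\beta)$, the
map can be chosen to be a homeomorphism which preserves $\lambda_X$.
\item If $\alpha$ and $\beta$ are measurably conjugate and $M$ has no element of
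prime order $p<d$, then they are algebraically conjugate.
\end{enumerate}
\end{theorem}

Both numerical bounds are optimal.

\begin{theorem}\label{sharp}
Let $d\ge3$ and let $p$ be a prime.
\begin{enumerate}
\item Some expansive mixing zero entropy algebraic $\Z^d$-action on a pro-$p$
group commutes with a measure preserving homeomorphism of degree exactly $d-1$.
\item If $p<d$, there are two such actions which are measurably conjugate but
not algebraically conjugate.
\end{enumerate}
\end{theorem}

We have not been able to remove (\ref{star}) from Theorem \ref{poly}. In
particular, the question whether the conjecture holds on all connected groups
(cf.\ \cite{B3}, \cite{EW}) is answered here only when the associated primes
have equal dimension. For other connected groups Theorem \ref{layers} leaves
open whether a layer of small dimension can contribute a non-affine term to a
layer of larger dimension.

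The proof of Theorem \ref{layers} starts from the idea, due to \cite{B3}, of
applying upper semicontinuity of entropy to $\Delta_hf$. As in \cite{KSp}, we
work along subspaces of $\R^d$ which may be irrational. The new points are that
the relevant entropy is in fact continuous (Proposition \ref{cont}), and that it
can be bounded below along enough subspaces (Proposition \ref{qi}). No measure
rigidity theorem is used. The examples in Theorem \ref{sharp} build on the
pointwise products introduced in \cite{B1}.

\section{Dual modules}

We recall the following facts. Proofs can be found in \cite{Sc1}, Theorem 6.5
and Proposition 19.4.

\begin{prop}\label{dict}
Let $(X,\alpha)$ be an algebraic $\Z^d$-action with dual module $M$.
\begin{enumerate}
\item $\alpha$ is mixing if and only if no prime in $\Ass(M)$ contains
$u^\n-1$ for a non-zero $\n$.
\item A mixing action $\alpha$ has zero entropy if and only if every prime in
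$\Ass(M)$ is non-principal, that is, has dimension at most $d-1$.
\end{enumerate}
\end{prop}

We call a prime ideal $\p$ {\it mixing} if it contains no $u^\n-1$ with
$\n\ne0$. Such a prime has positive dimension. Let $K_\p$ be the field of
fractions of $R/\p$. Its transcendence degree over the prime field is
$\dim\p-1$ in characteristic zero and $\dim\p$ otherwise.

We shall use three standard facts about associated primes. The minimal primes
over $\ann(b)$, for $b\in M$, belong to $\Ass(M)$. A finitely generated module
$E$ embeds in a finite direct sum of finitely generated modules, each with a
single associated prime, which lies in $\Ass(E)$. Finally, if a module has a
single associated prime $\q$, then it is the union of the submodules annihilated
by $\q^i$, $i\ge0$, and the successive quotients of this chain are torsion free
$R/\q$-modules.

A {\it direction} of a prime $\q$ is a vector
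$v=(\log|u_1|,\dots,\log|u_d|)\in\R^d$, where $|\cdot|$ is an absolute value on
$K_\q$ which is either non-archimedean or induced by an embedding in $\C$.

\begin{lemma}\label{span}
The directions of a mixing prime $\q$ span $\R^d$.
\end{lemma}
\pf Let $\Gamma$ be the group of all $\n$ such that $u^\n\in K_\q$ is algebraic
over the prime field. If $\n\notin\Gamma$, some discrete valuation of $K_\q$
which is trivial on the prime field is non-zero at $u^\n$. Such valuations give
rational directions whose common annihilator in $\Z^d$ is $\Gamma$. Hence they
span $\Gamma^\perp$. In positive characteristic $\Gamma=\{0\}$, since $\q$ is
mixing. In characteristic zero, $\n\mapsto u^\n$ identifies $\Gamma$ with a
torsion free group of $S$-units in a number field. The logarithmic embedding
maps this group isomorphically onto a discrete group. So the forms
$\n\mapsto\log|u^\n|$ span the dual of $\Gamma\otimes\R$. As every absolute
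value of the number field extends to $K_\q$, the lemma follows. \done

We fix a translation invariant metric $\rho$ on $Y$. For a finite set
$S\subset\Z^d$ we put
$$U(S,\varepsilon)=\{y\in Y\ |\ \rho(\beta(\n)y,0)<\varepsilon\ \
\forall\n\in S\}.$$

\begin{lemma}\label{box}
Suppose that $N$ is finitely generated and that $N=N_k$ for some $k\ge1$. There
is a constant $C$ such that for every $\varepsilon>0$ and all sufficiently large
$T$,
$$\lambda_Y\big(U(\{-T,\dots,T\}^d,\varepsilon)\big)\ge e^{-CT^k}.$$
\end{lemma}
\pf It is enough to prove this bound for the set
$$\{y\ |\ |(u^\n g)(y)-1|<\eta\ \ \forall g\in G,\ \|\n\|_\infty\le T\},$$
where $G\subset N$ is finite and $\eta>0$, with $C$ independent of $G$ and
$\eta$. This property passes to finite direct sums and to submodules. So we may
assume that $\Ass(N)=\{\p\}$, with $\dim\p\le k$.

Order the variables so that $u_1,\dots,u_r$ is a transcendence basis of $K_\p$.
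Put $R'=\Z[u_1,\dots,u_r]$ and $\Sigma=R'\setminus\p$. Then $N$ embeds in
$\Sigma^{-1}N$, and we may compute the measure in the dual group of
$\Sigma^{-1}N$. Since a power of $\p$ annihilates $N$, the module
$\Sigma^{-1}N$ has finitely many generators $g_1,\dots,g_l$ over
$\Sigma^{-1}R'$. Choose $c\in\Sigma$ such that every $cu_i^{\pm1}g_j$ lies in
$R'g_1+\cdots+R'g_l$, and choose $c'\in\Sigma$ such that $c'G$ lies there too.
For $g\in G$, $\|\n\|_\infty\le T$ and large $T$, the element $c'c^{dT}u^\n g$
is then a combination of the $g_j$ whose coefficients are polynomials of degree
$O(T)$ and height $e^{O(T)}$. Hence there are at most $C_1T^r$ elements of
$\Sigma^{-1}N$ of which all these $u^\n g$ are integer combinations, with
coefficients of total absolute value at most $e^{C_1T}$. Here $C_1$ does not
depend on $G$.

If $\p\cap\Z=\{0\}$, then $r\le k-1$. By the pigeonhole principle, the set on
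which these $C_1T^r$ characters all have argument at most $2\pi/q$ in absolute
value has measure at least $q^{-C_1T^r}$. We take $q=\lceil e^{2C_1T}\rceil$. If
$\p$ contains a prime $p$, then $r\le k$ and $p^aN=0$ for some $a$. The common
kernel of the characters then has measure at least $p^{-aC_1T^r}$. \done

\section{Quasi-independent sets}

A finite family $(a_j)_{j\in J}$ in an abelian group is {\it quasi-independent}
if distinct subsets of $J$ have distinct sums. Equivalently, it satisfies no
non-trivial relation with coefficients in $\{-1,0,1\}$.

\begin{lemma}\label{sauer}
There is a constant $c>0$ such that, for large $n$, every family of $n$ elements
with at least $e^{n/8}$ distinct subset sums has a quasi-independent subfamily
of size at least $cn$.
\end{lemma}
\pf Give the indices the weights $1,2,4,\dots$, and for each subset sum select
the subset of least total weight which has that sum. By the Sauer--Shelah lemma
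there is a set $J$ of size at least $cn$ all of whose subsets are of the form
$I\cap J$ with $I$ selected. Suppose that $J_1,J_2\subset J$ have the same sum
and that $J_2$ is lighter than $J_1$. Take a selected $I$ with $I\cap J=J_1$.
Then $(I\setminus J)\cup J_2$ has the same sum as $I$ and is lighter, which is
impossible. \done

For a linear map $A:\R^k\to\R^d$, $t\in[0,1)^d$ and $j\in\Z^k$ we write
$$\n_j(t)=\lfloor t+Aj\rfloor\in\Z^d,$$
the integer part being taken in each coordinate. Let $I_T=\{0,\dots,T-1\}^k$. We
say that $A$ is {\it adapted} to a prime $\p$ if, for all large $T$ and all $t$,
there is a set $J(t)\subset I_T$ of size $\lceil cT^k\rceil$ such that the
family $(u^{\n_j(t)})_{j\in J(t)}$ is quasi-independent in $R/\p$.

\begin{prop}\label{qi}
Let $1\le k\le d-1$ and let $\p$ be a mixing prime with $\dim\p\ge k$. There is
a proper subspace $L\subset\R^d$ such that, for every $v\in\R^d\setminus L$,
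some linear map $A:\R^k\to v^\perp$ is adapted to $\p$.
\end{prop}
\pf By Lemma \ref{sauer} it is enough to find $A$ such that the family
$(u^{\n_j(t)})_{j\in I_T}$ always has at least $e^{T^k/8}$ subset sums in
$R/\p$.

\medskip\noindent
{\it Case 1: $K_\p$ has a valuation, with values in some ordered group, for
which the values of the monomials form an abelian group of rank at least $k$.}

Mapping this group onto $\Z^k$, we get a surjection $\pi:\Z^d\to\Z^k$, which we
extend linearly to $\R^d$. Let $L=(\ker\pi)^\perp$, a subspace of dimension
$k<d$. If $v\notin L$, then $\pi(v^\perp)=\R^k$. We choose $A:\R^k\to v^\perp$
so that $\pi A$ is a large multiple of the identity. Then the $\pi(\n_j(t))$ are
distinct. So the $u^{\n_j(t)}$ have distinct valuations, and all their subset
sums are distinct.

\medskip
Case 1 applies whenever $k$ of the $u_i$ are algebraically independent, since we
can give them independent values and extend the valuation to $K_\p$. So we may
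assume that $K_\p$ has characteristic zero and transcendence degree $k-1$. Let
$Z\subset\C^d$ be the inverse image, under the coordinatewise exponential, of
the smooth locus of the complex variety of $\p$. It is a complex manifold of
dimension $k-1$. We write $E_z\subset\C^d$ for its tangent space at $z$, and we
extend the inner product of $\R^d$ bilinearly to $\C^d$.

\medskip\noindent
{\it Case 2: $\re z\in E_z$ for every $z\in Z$.}

Let $z(s)$ be a holomorphic parametrization of a piece of $Z$ by a ball centred
at $0$. The expression
$$\big(z(s)+\overline{z(s')}\big)\wedge\frac{\partial z}{\partial s_1}(s)
\wedge\cdots\wedge\frac{\partial z}{\partial s_{k-1}}(s)$$
is holomorphic in $s$, antiholomorphic in $s'$, and zero for $s=s'$. Hence it
vanishes identically. Taking $s=0$, we see that $z(s')-z(0)$ lies in
$\overline{E_{z(0)}}$ for all $s'$. So our piece of $Z$ is open in an affine
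subspace, and the corresponding component of the variety is a coset of a proper
algebraic subgroup of $(\C^\times)^d$. Some monomial $u^\n$ with $\n\neq0$ is
constant on that component, and therefore $\zeta=u^\n\in K_\p$ is algebraic
over $\Q$.

It follows that $\ip z\n$ is locally constant on all of $Z$. Thus $\n$
annihilates each $E_z$, and $\ip{\re z}\n=0$ on $Z$. So all conjugates of
$\zeta$ have modulus one. As $\p$ is mixing, $\zeta$ is not a root of unity, and
by Kronecker's theorem it is not an algebraic integer. We choose a valuation of
$\Q(\zeta)$ which is non-zero at $\zeta$. We give $k-1$ algebraically
independent variables new independent values, and extend to $K_\p$. This brings
us back to Case 1.

\medskip\noindent
{\it Case 3: there is $z_0\in Z$ such that $w=\re z_0\notin E_{z_0}$.}

Let $L=\R^d\cap(E_{z_0}+\C w)$, which has dimension at most $k$, and let
$v\notin L$. Choose $e_k\in v^\perp$ with $\ip w{e_k}=1$. A vector of $E_{z_0}$
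annihilated by $v^\perp\cap w^\perp$ lies in $\C v+\C w$, and is therefore zero.
Hence there are $e_1,\dots,e_{k-1}\in v^\perp\cap w^\perp$ such that the
functions $\ip z{e_i}$ are holomorphic coordinates on $Z$ near $z_0$. We obtain
a smooth map $s\mapsto z(s)\in Z$, defined near $0$ in $\R^{k-1}$, with
$$\ip{z(s)}{e_i}=\ip{z_0}{e_i}+\sqrt{-1}\,s_i\quad(i<k),\qquad
\re\ip{z(s)}{e_k}\ge1/2.$$
The numbers $\ip{z_0}{e_i}$, $i<k$, are purely imaginary. Let $\mu$ be a
probability measure on the domain of this map with a smooth compactly supported
density. For $k=1$ the domain is a point.

Put $Aj=D(j_1e_1+\cdots+j_ke_k)$ with $D$ large, and write $j=(j',l)$ with
$j'\in\Z^{k-1}$. The value of $u^{\n_j(t)}$ at $\exp z(s)$ is
$e^{Dl\ip{z(s)}{e_k}}\psi_j(s)$, where
$$\psi_j(s)=c_j\,e^{\sqrt{-1}D\ip{j'}s}\,e^{\ip{z(s)}{r_j}},\qquad|c_j|=1,
\quad r_j=\n_j(t)-Aj\in[-1,1]^d.$$
The norms of the $\psi_j$ in $L^2(\mu)$ lie between two positive constants.
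Integrating by parts $k$ times shows that the inner product of $\psi_{(j',l)}$
and $\psi_{(j'',l)}$ is $O((D\|j'-j''\|)^{-k})$ for $j'\ne j''$, and this is
summable over $\Z^{k-1}$. So there are $C_1,C_2>0$ such that, for all large $D$
and all $t$ and $l$, we have an inequality of Ingham type,
$$C_1\|a\|_2\le\Big\|\sum_{j'}a_{j'}\psi_{(j',l)}\Big\|_{L^2(\mu)}\le
C_2\|a\|_2.$$

Let $n=T^{k-1}$. Take a maximal family of subsets of $\{0,\dots,T-1\}^{k-1}$
whose pairwise symmetric differences have size at least $n/4$. By Hoeffding's
inequality it has at least $e^{n/8}$ members. Choosing one member for each
$l=0,\dots,T-1$ gives at least $e^{T^k/8}$ subsets of $I_T$. Given two of them,
let $l$ be the last index at which they differ. We evaluate the difference of
their sums at $\exp z(s)$ and divide by $e^{Dl\ip{z(s)}{e_k}}$. The result has
norm at least
$$\frac{C_1}2\sqrt n-C_2\sqrt n\sum_{i\ge1}e^{-Di/2}$$
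in $L^2(\mu)$. This is positive for large $D$, so the two sums are distinct in
$R/\p$. \done

\section{Entropy of differences}

Until the proof of Theorem \ref{layers} we assume that $N$ is finitely generated
and that $N=N_k$ for some $k\ge1$. We fix an equivariant map $f:X\to Y$ and a
linear map $A:\R^k\to\R^d$. We shall often use the fact that $\Delta_hf$ depends
continuously on $h$ for convergence in measure.

We identify $[0,1)^d$ with $\R^d/\Z^d$ and put $\Omega=[0,1)^d\times X$. The
formula
$$\tau_j(t,h,x)=\big(t+Aj-\n_j(t),\ \alpha(\n_j(t))h,\ \alpha(\n_j(t))x\big)$$
defines a $\Z^k$-action on $\Omega\times X$, which has $\Omega$ as a factor. Let
$\cM$ be the set of invariant probability measures on $\Omega$ whose first
marginal is Lebesgue measure, with the weak$^*$ topology. For $\sigma\in\cM$ we
equip $\Omega\times X$ with the invariant measure $\sigma\times\lambda_X$. The
map $F(t,h,x)=\Delta_hf(x)$ satisfies
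$$F\circ\tau_j=\beta(\n_j(t))F\quad\mbox{a.e.}$$

Finite Borel partitions $\cP$ of $X$ and $\cQ$ of $Y$ are regarded as partitions
of $\Omega\times X$ by means of $x$ and $F$ respectively. We write $\cQ^T$ and
$\cQ^\infty$ for the joins of the translates of $\cQ$ over $I_T$ and over
$\Z^k$. Let $\cA$ be the $\sigma$-algebra generated by $(t,h)$. We define
$$\ent_\sigma(\cQ|\cA)=\lim_{T\to\infty}T^{-k}H_\sigma(\cQ^T|\cA),\qquad
e(\sigma)=\sup_\cQ\ \ent_\sigma(\cQ|\cA).$$
The limit is also the infimum over $T$, and we use the same notation with other
invariant $\sigma$-algebras in place of $\cA$. Applying $\alpha(\m)$ to both $h$
and $x$ commutes with $\tau$ and replaces $F$ by $\beta(\m)F$. Therefore
\begin{equation}\label{inv}
e\big(({\rm Id}\times\alpha(\m))_*\sigma\big)=e(\sigma)\quad\forall\m\in\Z^d.
\end{equation}

The next lemma adapts an argument from Section 3 of \cite{B3}.

\begin{lemma}\label{tail}
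For every $\delta>0$ there is $\gamma>0$ such that
$e(\sigma)\le\ent_\sigma(\cQ|\cA)+\delta$ for all $\sigma\in\cM$ and all $\cQ$
whose atoms have diameter less than $\gamma$.
\end{lemma}
\pf Let $S_T=\{\n_j(0)\ |\ j\in I_T\}$. Let $\kappa(\varepsilon)$ be the limit
of $-T^{-k}\log\lambda_Y(U(S_T,\varepsilon))$ along a fixed non-principal
ultrafilter. By Lemma \ref{box} the function $\kappa$ is bounded. So we can
choose $\varepsilon_0$ with $\kappa(\varepsilon)<\kappa(2\varepsilon_0)+\delta$
for all $\varepsilon$. For $\varepsilon\le\varepsilon_0$, take a maximal
disjoint family of translates of $U(S_T,\varepsilon)$ centred in
$U(S_T,\varepsilon_0)$. These translates lie in $U(S_T,2\varepsilon_0)$.
Comparing measures, we see that for infinitely many $T$ the set
$U(S_T,\varepsilon_0)$ is covered by at most $e^{\delta T^k}$ translates of
$U(S_T,2\varepsilon)$.

We have $\n_j(t)-\n_j(0)\in\{0,1\}^d$. Hence, if $\gamma$ is small in terms of
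$\varepsilon_0$, then $t$ and the atom of $\cQ^T$ confine $F$ to a translate of
$U(S_T,\varepsilon_0)$. Let $\cQ'$ be any finite partition of $Y$ and let
$\eta>0$ be small. Choose compact subsets of the atoms of $\cQ'$ whose union
contains $F$ with probability at least $1-\eta$. If $\varepsilon$ is small in
terms of the distances between these sets, then $t$ and a translate of
$U(S_T,2\varepsilon)$ containing $F$ determine the $\cQ'$-atom of each
$F\circ\tau_j$, with probability of error at most $\eta$. By Fano's inequality,
for infinitely many $T$,
$$T^{-k}H_\sigma\big((\cQ')^T|\cQ^T\vee\cA\big)\le
\delta+H(\eta,1-\eta)+\eta\log|\cQ'|.$$
Letting $T\to\infty$ and then $\eta\to0$ gives
$\ent_\sigma(\cQ'|\cA)\le\ent_\sigma(\cQ|\cA)+\delta$. \done

\begin{prop}\label{cont}
The function $e$ is finite and continuous on $\cM$.
\end{prop}
\pf Finiteness follows from Lemma \ref{tail}. Fix $\sigma_0\in\cM$ and
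$\delta>0$. Choose $\cQ$ as in Lemma \ref{tail}, with boundaries which are null
for the law of $F$ under $\sigma_0$. Since $F$ is a function of $(t,h,x)$, we
can choose $\cP$ with $\lambda_X$-null boundaries and
$H_{\sigma_0}(\cQ|\cP\vee\cA)<\delta$.

We claim that $\ent_\sigma(\cQ|\cA)$ and $\ent_\sigma(\cP|\cQ^\infty\vee\cA)$
are upper semicontinuous at $\sigma_0$. Each can be bounded above by fixing $T$,
replacing $\cQ^\infty$ by a finite join, and replacing $\cA$ by a finite
partition of $\Omega$ with $\sigma_0$-null boundaries. At $\sigma_0$ the infimum
of these bounds is the quantity itself. The joint law of $(t,h,x,F)$ depends
continuously on $\sigma$, and each $\n_j(t)$ is locally constant outside a
closed null set. So each bound is continuous at $\sigma_0$, and the claim
follows. By Lemma \ref{tail},
$$\limsup_{\sigma\to\sigma_0}e(\sigma)\le e(\sigma_0)+\delta.$$

For the other direction we expand $\ent_\sigma(\cP\vee\cQ|\cA)$ in two ways by
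the Pinsker formula (cf.\ \cite{WZ}). This gives
$$\ent_\sigma(\cQ|\cA)=\ent_\sigma(\cP|\cA)
-\ent_\sigma(\cP|\cQ^\infty\vee\cA)+\ent_\sigma(\cQ|\cP^\infty\vee\cA).$$
The first term on the right does not depend on $\sigma$, because $t$ is uniform
and $x$ is independent of $(t,h)$. The last term is non-negative, and is less
than $\delta$ at $\sigma_0$. By the claim,
$$\liminf_{\sigma\to\sigma_0}e(\sigma)\ge\ent_{\sigma_0}(\cQ|\cA)-\delta\ge
e(\sigma_0)-2\delta.$$
Since $\delta$ was arbitrary, $e$ is continuous at $\sigma_0$. \done

For a submodule $M'\subset M$, let $\sigma_{M'}\in\cM$ be the product of
Lebesgue measure and the Haar measure of $(M')^\perp$. We write
$e(M')=e(\sigma_{M'})$. Since $\Delta_0f=0$, we have $e(M)=0$.

\begin{lemma}\label{step}
Let $M'\subset M''\subset M$ be submodules such that $M''/M'$ is a torsion free
$R/\q$-module for a prime $\q$. If $A(\R^k)\subset v^\perp$ for a non-zero
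direction $v$ of $\q$, then $e(M')=e(M'')$.
\end{lemma}
\pf Embed $M''/M'$ in a vector space over $K_\q$ and choose a basis. For
$b\in M''$ with coordinates $b_i$ put $\|b\|^2=\sum|b_i|^2$, using the absolute
value which defines $v$. Then $\|u^\n b\|=e^{\ip v\n}\|b\|$, and $\|b\|=0$
exactly when $b\in M'$.

For $s>0$ the function $\exp(-s|\cdot|^2)$ is positive definite on the additive
group $K_\q$. Indeed, it is a Gaussian in the archimedean case, and an average
of indicator functions of subgroups otherwise. So there is a probability measure
$\nu_s$ on $X$ whose Fourier transform is $\exp(-s\|b\|^2)$ on $M''$ and zero
elsewhere. It satisfies $\alpha(\n)_*\nu_s=\nu_{s\exp(2\ip v\n)}$.

Let $\sigma_s$ be the measure on $\Omega$ for which $t$ is uniform and $h$ has
conditional law $\nu_{s\exp(-2\ip vt)}$. If $t'=t+Aj-\n_j(t)$, then
$\ip v{t'}=\ip vt-\ip v{\n_j(t)}$. Hence $\sigma_s\in\cM$. By (\ref{inv}),
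$e(\sigma_s)$ takes the same value at all $s=\exp(2\ip v\m)$, $\m\in\Z^d$. Now
$\sigma_s\to\sigma_{M''}$ as $s\to0$, and $\sigma_s\to\sigma_{M'}$ as
$s\to\infty$. The lemma follows from Proposition \ref{cont}. \done

\begin{lemma}\label{lower}
Suppose that $A$ is adapted to $\p$ and that $e(M')=0$. Let $\chi\in N$, and let
$b\in M$ satisfy $\ann(b)\subset\p$. Then the function
$$\Phi(h)=\int\chi(\Delta_hf(x))\,\overline{b(x)}\,d\lambda_X(x)$$
vanishes on $(M')^\perp$.
\end{lemma}
\pf Let $\eta,\xi>0$. Choose a function $q$ from $Y$ to the closed unit disc
which is constant on the atoms of a finite partition $\cQ$ and satisfies
$|q-\chi|<\eta$. For large $T$ take the sets $J(t)\subset I_T$ from the
definition of an adapted map. We may assume that $J(t)$ depends only on
$(\n_j(t))_{j\in I_T}$.

Fix $(t,h)$, and write $J=J(t)$, $h_j=\alpha(\n_j(t))h$ and $b_j=u^{\n_j(t)}b$.
Since $\ann(b)\subset\p$, the characters $b_j$, $j\in J$, are quasi-independent.
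For any numbers $c_j$ with $|c_j|\le1$, the usual Riesz product estimate gives
\begin{align*}
\int\exp\Big(\xi\sum_{j\in J}\re(c_j\overline{b_j})\Big)d\lambda_X
&\le\int\prod_{j\in J}\big(\cosh\xi+\re(c_j\overline{b_j})\sinh\xi\big)
d\lambda_X\\
&=(\cosh\xi)^{|J|}\le e^{\xi^2|J|/2}.
\end{align*}
In the fibre over $(t,h)$, the numbers
$c_j=\overline{\Phi(h_j)}\,q(F\circ\tau_j)$ are constant on each atom
$C\subset X$ of $\cQ^T$. By Jensen's inequality the mean of
$\xi\sum\re(c_j\overline{b_j})$ over $C$ is at most
$-\log\lambda_X(C)+\xi^2|J|/2$. On the other hand, the integral of
$q(F\circ\tau_j)\overline{b_j}$ over $X$ is within $\eta$ of $\Phi(h_j)$.
Averaging over the atoms, we get
$$\xi\sum_{j\in J}\big(|\Phi(h_j)|^2-\eta\big)\le
-\sum_C\lambda_X(C)\log\lambda_X(C)+\xi^2|J|/2.$$
We integrate with respect to $\sigma_{M'}$ and divide by $\xi\lceil cT^k\rceil$.
Given $t$, each $h_j$ is Haar distributed on $(M')^\perp$. Since $e(M')=0$,
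letting $T\to\infty$ shows that the mean of $|\Phi|^2$ over $(M')^\perp$ is at
most $\eta+\xi/2$. As $\eta$ and $\xi$ are arbitrary and $\Phi$ is continuous,
this proves the lemma. \done

\noindent{\bf Proof of Theorem \ref{layers}.}
1) We must show that $\Delta_w(\chi\circ f)$ is constant for $\chi\in N_k$ and
$w\in X_{k-1}$. The constant $\theta_k(w)=\Delta_wf$ mod $Y_k$ is then additive,
continuous and equivariant in $w$. Replacing $N$ by $R\chi$, we may assume that
$N$ is finitely generated and that $N=N_k$.

Fix $\p\in\Ass(M)$ with $\dim\p\ge k$. Consider the submodule
$M(\p)=\{b\ |\ \ann(b)\not\subset\p\}$ and the closed invariant subgroups
$$W=M(\p)^\perp,\qquad
X'=\{h\in X\ |\ \Delta_w\Delta_hf=0\ \ \forall w\in W\}.$$
We claim that $X'=X$. Otherwise we can choose a non-zero $a\in(X')^\perp$ whose
annihilator $\q$ is prime. Both $\p$ and $\q$ are mixing. By Lemma \ref{span}
and Proposition \ref{qi} there are a non-zero direction $v$ of $\q$ and a map
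$A:\R^k\to v^\perp$ adapted to $\p$. We define $e$ using this map.

Let $M^0\subset M$ be a submodule maximal subject to $M^0\cap Ra=\{0\}$. Every
non-zero submodule of $M/M^0$ meets the image of $Ra\cong R/\q$ non-trivially,
so $\Ass(M/M^0)=\{\q\}$. Hence the submodules
$M^i=\{b\ |\ \q^ib\subset M^0\}$ increase to $M$, and each $M^{i+1}/M^i$ is a
torsion free $R/\q$-module. By Lemma \ref{step} and Proposition \ref{cont},
$$e(M^0)=e(M^1)=\cdots=\lim_{i\to\infty}e(M^i)=e(M)=0.$$
By Lemma \ref{lower}, for $h\in(M^0)^\perp$ and $\chi\in N$ the Fourier
transform of $\chi\circ\Delta_hf$ is supported on $M(\p)$. This means that
$\Delta_hf$ is $W$-invariant. Thus $(M^0)^\perp\subset X'$, and so $a\in M^0$.
This contradiction proves the claim.

It follows that $\Delta_wf$ is constant for all $w\in M(\p)^\perp$. The set of
all $w$ for which $\Delta_wf$ is constant is a closed subgroup. Its annihilator
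lies in $M(\p)$ for every $\p\in\Ass(M)$ of dimension at least $k$. If
$b\notin M_{k-1}$, some minimal prime over $\ann(b)$ is such a $\p$, and then
$b\notin M(\p)$. So the annihilator lies in $M_{k-1}$, and the subgroup contains
$X_{k-1}$.

\medskip
2) The dual of $\theta_k$ is a module homomorphism $N_k\to M/M_{k-1}$. If it
sends $\chi$ to the class of $b$, then $\ann(\chi)b\subset M_{k-1}$. Hence
$b\in M_k$, and $b\in M_{k-1}$ if $\chi\in N_{k-1}$. So we get a homomorphism
$N_k/N_{k-1}\to M_k/M_{k-1}$. It is characterized by the property that
$$\chi\circ f=b\cdot\psi\quad\mbox{with $\psi$ invariant under }X_{k-1}.$$
In particular $\chi\circ f$ is $X_k$-invariant. Thus $f$ pulls $Y_k$-invariant
functions back to $X_k$-invariant functions, and this is trivially true for
$k=0$ as well.

The same statements hold for $g=f^{-1}$. Write $b\circ g=\chi'\cdot\psi'$ with
$\psi'$ invariant under $Y_{k-1}$. Then
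$\chi=\chi'\cdot\psi'\cdot(\psi\circ g)$, and the last two factors are
$Y_{k-1}$-invariant. So $\chi$ and $\chi'$ agree modulo $N_{k-1}$. By symmetry,
the homomorphisms attached to $f$ and $g$ are inverse to each other. Finally,
the primes of dimension $k$ in $\Ass(M)$ are precisely the primes associated
with $M_k/M_{k-1}$, as one sees by localizing. Hence $\Ass(M)=\Ass(N)$.

\medskip
3) Let $k$ be the common dimension. By 2) we have $X_{k-1}=X$ and $Y_k=\{0\}$.
By 1) the map $f-\theta_k$ is constant. \done

\section{Polynomial maps}

From now on characters take values in $\R/\Z$, and $\alpha$ is mixing. For
$m\ge2$ let $\cB_m$ be the group of continuous maps $X^m\to\R/\Z$ which are
additive in each variable. The diagonal action of $\Z^d$ makes it an $R$-module.
By duality, continuous equivariant $m$-additive maps $X^m\to Y$ correspond to
module homomorphisms $N\to\cB_m$. We write $M[p]=\{b\in M\ |\ pb=0\}$, and take
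tensor products over $\F_p$.

\begin{lemma}\label{multi}
Let $m\ge2$.
\begin{enumerate}
\item $\cB_m$ is a torsion group, and $\cB_m[p]=M[p]^{\otimes m}$ for every
prime $p$.
\item If $B\in\cB_m$ is non-zero, there are a prime $p$ and $p$-components
$V_1,\dots,V_m$ of $M$ with $V_1\cdots V_m\subset V_p(\ann(B))$.
\item For any $p$-components $V_1,\dots,V_m$ of $M$, the prime ideal of all
$r\in R$ vanishing on $V_1\cdots V_m$ is the annihilator of an element of
$M[p]^{\otimes m}$.
\item The closure of such a product $V_1\cdots V_m$ has dimension at least
$\min(m,d)$. Consequently, so does every non-zero element of $\cB_m$.
\end{enumerate}
\end{lemma}
\pf 1) The map $(x_2,\dots,x_m)\mapsto B(\cdot,x_2,\dots,x_m)$ is continuous
from a compact space to the discrete group $M$, so it has finite image. As it is
additive in $x_2$, its image consists of torsion elements. So $B$ has finite
order. If $pB=0$, then $B$ is locally constant. It is then a multilinear form on
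a finite quotient of $X/pX$, that is, an element of $M[p]^{\otimes m}$.

2), 3) Let $\q_1,\dots,\q_m\in\Ass(M)$ contain $p$. Since $\F_p$ is perfect, the
ring
$$\Lambda=R/\q_1\otimes\cdots\otimes R/\q_m$$
is reduced. Its minimal primes are the ideals of the sets
$V_1\times\cdots\times V_m$, where $V_i$ is a component of $V_p(\q_i)$. An
element $r\in R$ acts on $\Lambda$ as multiplication by the function
$r(z_1\cdots z_m)$. Each minimal prime is the annihilator of an element of
$\Lambda$, and $\Lambda$ embeds in $M[p]^{\otimes m}$. This proves 3). The
annihilator of any non-zero element of $\Lambda$ lies in a minimal prime, which
proves 2) for $B\in\Lambda$.

In general we replace $B$ by a multiple of prime order $p$. Then
$B\in E^{\otimes m}$ for a finitely generated submodule $E\subset M[p]$. By the
facts recalled in Section 2, $E$ has a finite filtration whose quotients are
finitely generated torsion free $R/\q$-modules with $\q\in\Ass(E)$. These embed
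in free $R/\q$-modules. So $E^{\otimes m}$ has a finite filtration whose
quotients embed in direct sums of rings $\Lambda$. Hence $\ann(B)$ annihilates a
non-zero element of some $\Lambda$, and 2) follows.

4) Let $V$ be a $p$-component and let $V'$ be a proper irreducible closed subset
of $(\overline\F_p^{\,\times})^d$. It is enough to show that
$\dim\overline{VV'}>\dim V'$. Otherwise $zV'=\overline{VV'}$ for all $z\in V$,
so $V$ lies in a coset of the stabilizer of $V'$. This is a proper algebraic
subgroup, so some $u^\n$ with $\n\ne0$ is constant on $V$. The constant is a
root of unity, which contradicts Proposition \ref{dict}. \done

The following lemma uses the failure of higher order mixing in positive
characteristic, an idea applied to equivariant maps in \cite{KS} and \cite{B2}.
We let $R$ act on measurable functions by $u^\n\phi=\phi\circ\alpha(\n)$.

\begin{lemma}\label{frob}
Let $\phi:X\to\R/\Z$ be measurable. If $p\phi=0$ and $r\phi=0$ for a prime $p$
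and some $r\in R\setminus pR$, then $\phi$ is a polynomial.
\end{lemma}
\pf Write $r\equiv\sum_{\n\in S}c_\n u^\n$ mod $p$, with no $c_\n$ divisible by
$p$. Raising $r$ to the power $p^i$ gives
$\sum c_\n\phi(\alpha(p^i\n)x)=0$ a.e. The law of $(\alpha(p^i\n)x)_{\n\in S}$
has all its Fourier coefficients in $\{0,1\}$. So along a subsequence it
converges to the Haar measure of a closed subgroup $G\subset X^S$. All the
marginals equal $\lambda_X$, and therefore integrals of products of bounded
measurable functions of the separate coordinates converge as well. Applying this
to $\prod\exp(2\pi\sqrt{-1}\,c_\n\phi(x_\n))$, we get
$$\sum_{\n\in S}c_\n\phi(x_\n)=0\quad\mbox{a.e. on }G.$$
Since $\alpha$ is mixing, $G$ projects onto $X\times X$ in any two coordinates.
Fix $\m\in S$, and let $h_\n\in X$ be arbitrary for $\n\ne\m$. Choose
$g_\n\in G$ with coordinate $h_\n$ at $\m$ and coordinate $0$ at $\n$. Applying
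all the $\Delta_{g_\n}$ to the displayed identity leaves
$\big(\prod_{\n\ne\m}\Delta_{h_\n}\big)\phi=0$. \done

\begin{prop}\label{degree}
Under the hypotheses of Theorem \ref{poly}, every equivariant map $f:X\to Y$
agrees a.e.\ with a continuous polynomial of degree at most $d-1$.
\end{prop}
\pf Let $N'$ be the submodule of all $\chi\in N$ such that $\chi\circ f$ is a
polynomial. If $\chi\circ f$ has degree exactly $m\ge2$, then
$\Delta_{h_1}\cdots\Delta_{h_m}(\chi\circ f)$ is a non-zero element of $\cB_m$
annihilated by $\ann(\chi)$. As $\chi$ has dimension at most $d-1$, Lemma
\ref{multi} gives $m\le d-1$.

We claim that $N'$ contains all elements of finite order. If not, there are
$\chi\notin N'$ and a prime $p$ with $p\chi\in N'$. Since $pR$ has dimension
$d$, there is $r\in\ann(\chi)\setminus pR$. The map
$$g(x,h_1,\dots,h_d)=\Delta_{h_1}\cdots\Delta_{h_d}f(x)$$
is equivariant for the diagonal action on $X^{d+1}$, which is mixing. Both $p$
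and $r$ annihilate $\chi\circ g$, so $\chi\circ g$ is a polynomial by Lemma
\ref{frob}. Taking differences in $x$ and using continuity in the $h_i$, we find
that $\chi\in N'$. This proves the claim.

Thus $\chi\circ g=0$ for all $\chi$ of finite order, so $g$ takes values in the
identity component $Y^\circ$ of $Y$. The primes associated with the dual of
$Y^\circ$ are the $\p\in\Ass(N)$ with $\p\cap\Z=\{0\}$. If there are none, then
$g=0$. Otherwise let $k$ be their largest dimension. By (\ref{star}) we have
$X_{k-1}=X$, so Theorem \ref{layers} shows that $g:X^{d+1}\to Y^\circ$ is
affine. By continuity in the $h_i$, the affine formula for $g$ holds for all
$h_1,\dots,h_d$ and a.e.\ $x$. It vanishes when $h_1=0$ and also when $h_2=0$.
So again $g=0$, and $f$ has degree at most $d-1$.

Finally, for $\chi\in N$ put $\psi=\exp(2\pi\sqrt{-1}\,\chi\circ f)$. The
identity $g=0$ gives
$$\psi(x)=\int_{X^d}\ \prod_{\emptyset\ne I\subset\{1,\dots,d\}}
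\psi\Big(x+\sum_{i\in I}h_i\Big)^{(-1)^{|I|+1}}dh_1\cdots dh_d\quad\mbox{a.e.}$$
The right side is continuous in $x$, because translation is continuous in
$L^1(X)$. Hence $f$ has a continuous version. \done

\section{Non rigid actions}

We now decide when non-affine maps occur, and construct the extremal examples.

\medskip\noindent{\bf Proof of Theorem \ref{poly}.}
1) This is Proposition \ref{degree}.

\medskip
2) If $f$ is equivariant and not affine, some $\chi\circ f$ has degree $m\ge2$.
As above, $\ann(\chi)$ annihilates a non-zero element of $\cB_m$. By Lemma
\ref{multi}, some product $V_1\cdots V_m$ of $p$-components lies in
$V_p(\ann(\chi))$. This product is irreducible, so it lies in $V_p(\p)$ for a
minimal prime $\p$ over $\ann(\chi)$, and $\p\in\Ass(N)$.

Conversely, suppose that $V_1\cdots V_m\subset V_p(\p)$. By Lemma \ref{multi},
$M[p]^{\otimes m}$ contains a copy of $R/\p'$ for a prime $\p'\supset\p$. Since
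$N$ is finitely generated and its localization at $\p'$ is non-zero, Nakayama's
lemma shows that $N/\p'N$ has positive rank over $R/\p'$. So there is a non-zero
homomorphism $N\to R/\p'\subset M[p]^{\otimes m}$. Let $B:X^m\to Y$ be the
corresponding equivariant $m$-additive map.

Choose $\chi$ with $\chi\circ B\ne0$ and a finite subgroup $E\subset M[p]$ with
$\chi\circ B\in E^{\otimes m}$. As $\alpha$ is mixing, the map
$\n\mapsto u^\n b$ is injective for $b\ne0$. So we can choose $\n_1,\dots,\n_m$
successively such that the sum of the $u^{\n_i}E$ is direct. The map
$$g(x)=B(\alpha(\n_1)x,\dots,\alpha(\n_m)x)$$
is equivariant. The function $\chi\circ g$ is a surjective homomorphism
$X\to\widehat E^{\,m}$ followed by a non-zero $m$-linear form. Hence $g$ is not
affine.

Now let $(X,\alpha)=(Y,\beta)$, and put $f(x)=x+g(x)$. We apply Theorem
\ref{layers} to $B$. If one argument of $B$ is a fixed element of $X_{k-1}$,
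then $B$ is constant modulo $X_k$ in the other arguments, and hence zero modulo
$X_k$. So $g(x)$ mod $X_k$ depends only on $x$ mod $X_{k-1}$. It follows that
$f$ induces maps $f_k$ of $X/X_k$, that $f_k$ covers $f_{k-1}$, and that $f_k$
commutes with translations by $X_{k-1}/X_k$. By induction each $f_k$ is a
homeomorphism preserving Haar measure. In particular this holds for $f=f_{d-1}$.

\medskip
3) Let $f$ be a measurable conjugacy. By Theorem \ref{layers} we have
$\Ass(M)=\Ass(N)$, so the hypotheses are symmetric in $X$ and $Y$. Thus $f$ and
$f^{-1}$ are continuous polynomials of degree at most $d-1$. Subtracting the
fixed point $f(0)$, we may assume that $f(0)=0$.

For $2\le m\le d-1$, Lemma \ref{multi} shows that every element of $\cB_m$ has
finite order prime to $m!$. If $f$ has degree $m\ge2$, its $m$-th difference can
therefore be written uniquely as $m!B_m$, where $B_m:X^m\to Y$ is symmetric,
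equivariant and $m$-additive. Then $f(x)-B_m(x,\dots,x)$ has smaller degree.
Repeating this, we obtain
$$f(x)=\theta(x)+\sum_{m=2}^{d-1}B_m(x,\dots,x),$$
where $\theta$ is a continuous equivariant homomorphism. Let $\theta'$ be the
first term of the corresponding expansion of $f^{-1}$. Composing the two
expansions gives
$$x=\theta'\theta(x)+\sum_{m\ge2}C_m(x,\dots,x),$$
with equivariant $m$-additive maps $C_m:X^m\to X$. By Lemma \ref{multi},
$C_m=0$ for $m\ge d$. Suppose that $C_m(x,\dots,x)$ is not identically zero for
some $m$, and take the largest such $m$. Applying $\Delta_h^m$ gives
$m!\,C_m(h,\dots,h)=0$ for all $h$. This is impossible, since $b\circ C_m$ has
order prime to $m!$ for every $b\in M$. Hence $\theta'\theta={\rm Id}$, and in
the same way $\theta\theta'={\rm Id}$. \done

\noindent{\bf Proof of Theorem \ref{sharp}.}
Choose distinct monic irreducible polynomials $g_1,\dots,g_d\in\F_p[t]$, and put
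$g^\n=g_1^{n_1}\cdots g_d^{n_d}$. For $1\le m\le d-1$ let $\p_m$ be the kernel
of the ring homomorphism
$$R\to\F_p(t_1,\dots,t_m),\qquad u^\n\mapsto g^\n(t_1)\cdots g^\n(t_m).$$
This is a mixing prime of dimension at most $m$. The dual of $R/\p_m$ is the
group shift $H_m\subset\F_p^{\Z^d}$ consisting of the sequences
$\n\mapsto\ell(g^\n(t_1)\cdots g^\n(t_m))$, where $\ell$ is an $\F_p$-linear
functional on $\F_p(t_1,\dots,t_m)$. By Proposition \ref{dict} the shift action
on $H_m$ is mixing and has zero entropy. A tensor product of $m$ functionals on
$\F_p(t)$ extends to a functional on $\F_p(t_1,\dots,t_m)$. Hence the pointwise
product of any $m$ elements of $H_1$ lies in $H_m$.

\medskip
1) On $X=H_1^{d-1}\times H_{d-1}$ we define
$$f(x_1,\dots,x_{d-1},y)=(x_1,\dots,x_{d-1},\ y+x_1\cdots x_{d-1}).$$
This is a homeomorphism which commutes with the shift. It preserves Haar measure
by Fubini's theorem. Its last coordinate contains a non-zero $(d-1)$-linear
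form, so its degree is exactly $d-1$.

\medskip
2) Since $p\le d-1$, the shift action on the product group $X=H_1\times H_p$ is
mixing and has zero entropy. Let $Y$ be the same space with the addition
$$(x,y)\oplus(x',y')=\Big(x+x',\ y+y'-\sum_{i=1}^{p-1}\frac1p\binom pi
x^i(x')^{p-i}\Big).$$
The last sum lies in $H_p$, so $Y$ is closed under $\oplus$. At each site of
$\Z^d$ this is the addition of Witt vectors of length two over $\F_p$, which
form the group $\Z/p^2\Z$. Thus $Y$ is a closed shift invariant subgroup of
$(\Z/p^2\Z)^{\Z^d}$. Its translations preserve
$\lambda_{H_1}\times\lambda_{H_p}$, which is therefore its Haar measure. So the
identity map is a measurable conjugacy from $X$ to $Y$. However, $pX=\{0\}$,
while every $(x,y)\in Y$ with $x\ne0$ has order $p^2$. Hence the two actions are
not algebraically conjugate. \done

\end{document}
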